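\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\wh}{\widehat}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\tp}{^{\top}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Spectral multipliers at the critical angle]
{Spectral multipliers at the critical angle for Ornstein-Uhlenbeck operators and symmetric contraction semigroups}
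\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $-A$ generate a symmetric contraction semigroup, or an analytic Ornstein-Uhlenbeck semigroup in any dimension, and let $m$ be bounded and holomorphic on the critical sector for $L^p$, of angle $\phi_p$. We prove that $m(A)$ is of weak type $(p,p)$ if $1<p<2$. For strong type we give a sufficient condition which, up to replacing a sum by a supremum, is necessary already for uniform multipliers of the one-dimensional Ornstein-Uhlenbeck operator. It follows that the optimal H\"ormander order on the boundary is $\frac12$, that the optimal H\"older order is $\frac12|\frac1p-\frac12|$, and that $\|A^{is}\|_p\lesssim e^{\phi_p|s|}$. We also find the exact damping under which the classical Ornstein-Uhlenbeck wave group is bounded on $L^p$.
\end{abstract}

\keywords{Ornstein-Uhlenbeck operator, symmetric contraction semigroup, spectral multiplier, imaginary powers, wave group}
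\subjclass[2020]{47A60, 47D03, 42B15, 60H07}
\maketitle

\section{Introduction}

This paper concerns the $L^p$-boundedness of spectral multipliers $m(A)$, in particular oscillating ones such as imaginary powers and wave operators. Here $-A$ is an Ornstein-Uhlenbeck operator, possibly infinite-dimensional and non-symmetric, or the generator of any symmetric contraction semigroup.

For the Laplacian on $\R^d$, oscillation is paid for with derivatives: by the theorem of Miyachi \cite{Miy} and Peral \cite{Per}, the wave operator loses exactly $(d-1)|\frac1p-\frac12|$ of them. Van Neerven and Portal \cite{NP} showed that no finite loss suffices for Ornstein-Uhlenbeck operators if $p\ne2$, and they proposed to develop a Gaussian counterpart of the theory of Fourier integral operators. The obstruction is holomorphy. Let
$$N=-\frac{d^2}{dx^2}+x\frac d{dx}\quad\hbox{on }L^2(\R,\gamma),$$
where $\gamma$ is the standard Gaussian measure, and let $\Sigma_\theta=\{z\neq0:|\arg z|<\theta\}$. Hebisch, Mauceri, and Meda \cite{HMM} proved that a continuous function $m$ with $\sup_{t>0}\|m(tN)\|_p<\infty$, $p\ne2$, extends to an element of $H^\infty(\Sigma_{\phi_p})$, where $\phi_p=\arcsin|1-\frac2p|$.

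One therefore asks which functions on this critical sector are multipliers. Conditions are imposed on the localised boundary values
\begin{equation}\label{eq:b}
b_t^\pm(r):=\chi(r)\,m(tre^{\pm i\phi_p}),\qquad t>0,
\end{equation}
where $\chi\in C_{\rm c}^\infty(\frac12,2)$ is non-negative and $\sum_{n\in\Z}\chi(2^{-n}r)=1$ for $r>0$. The {\em H\"ormander condition of order $J$} requires these functions to be bounded in $W^{J,2}(\R)$. After the work of Stein \cite{Ste} and Cowling \cite{Cow} on larger sectors, Carbonaro and Dragi\v cevi\'c \cite{CD1} reached the critical angle.

\begin{theorem}[Carbonaro-Dragi\v cevi\'c]
Let $-A$ generate a symmetric contraction semigroup and let $1<p<\infty$, $p\ne2$. If $m\in H^\infty(\Sigma_{\phi_p})$ satisfies the H\"ormander condition of an order $J>\frac32$, then $m(A)$ is bounded on $L^p$. Moreover, $\|A^{is}\|_p\lesssim(1+|s|)^{1/2}e^{\phi_p|s|}$.
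\end{theorem}

For the classical Ornstein-Uhlenbeck operator on $\R^d$, Mauceri, Meda, and Sj\"ogren \cite{MMS}, improving on \cite{GMMST}, had obtained $J>1$ and the bound $e^{\phi_p|s|}$. They use the Mehler kernel, and their constants depend on $d$. Non-symmetric Ornstein-Uhlenbeck operators have a larger critical angle, again denoted by $\phi_p$, and a bounded $H^\infty$-calculus on every sector beyond it \cite{CD2}. For recent work on the angle in vector-valued spaces, see \cite{He,Nee}.

We prove the sharp results at the critical angle.

\begin{theorem}\label{thm:intro}
Let $-A$ generate a symmetric contraction semigroup or an analytic Ornstein-Uhlenbeck semigroup. Let $1<p<\infty$, $p\ne2$, and $m\in H^\infty(\Sigma_{\phi_p})$.
\begin{enumerate}[\rm(i)]
\item If $p<2$, then $m(A)$ is of weak type $(p,p)$.
\item $m(A)$ is bounded on $L^p$ if $m$ satisfies the H\"ormander condition of an order $J>\frac12$, or if the functions $b_t^\pm$ are bounded in $C^\alpha(\R)$ for some $\alpha>\frac12|\frac1p-\frac12|$.
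\item $\|A^{is}\|_p\lesssim e^{\phi_p|s|}$ for all $s\in\R$.
\item $\|e^{-s\sqrt A}e^{it\sqrt A}\|_p\lesssim1$ whenever $s\ge|t|\tan(\phi_p/2)$.
\end{enumerate}
The bounds depend on $A$ only through $\phi_p$. For $A=N$, the two thresholds in {\rm(ii)}, the bound in {\rm(iii)}, and the range in {\rm(iv)} are optimal.
\end{theorem}

Assertion (iv) is the Gaussian substitute for the Miyachi-Peral theorem: once the necessary exponential damping is applied, no derivatives are lost in any dimension. The H\"older threshold in (ii) is half of that for Fourier multipliers on $\R$. Both facts come from a second dyadic decomposition, reminiscent of that of Seeger, Sogge, and Stein \cite{SSS}. Let $c_j(m,t)$ denote the $L^p$ Fourier multiplier norm of the part of $b_t^\pm$ with frequency $2^j$, {\em measured only on intervals of length $2^{-j/2}$}; see \eqref{eq:cj}. Our main theorem reads as follows in the symmetric case.

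\begin{theorem}\label{thm:two-sided}
Let $1<p<\infty$, $p\ne2$, and let $-A$ range over all generators of symmetric contraction semigroups. For every $m\in H^\infty(\Sigma_{\phi_p})$,
$$\sup_{t>0}\,\sup_{j\ge0}c_j(m,t)\ \lesssim\ \sup_{t>0}\|m(tN)\|_p\ \le\ \sup_A\|m(A)\|_p\ \lesssim\ \sup_{t>0}\sum_{j\ge0}c_j(m,t).$$
\end{theorem}

The gap between the supremum and the sum remains, so this is not a full characterisation. It does show that, up to a Dini condition, uniform multipliers of the single operator $N$ are multipliers of all symmetric contraction semigroups (Corollary \ref{cor:Dini}).

\medskip
The paper is organised as follows. Section \ref{sec:setting} fixes the setting. In Section \ref{sec:local} we reduce to one dyadic piece of $m$ by a commutator estimate in weighted $L^2$-spaces. Section \ref{sec:weak} contains the weak type estimate. The upper bound of Theorem \ref{thm:two-sided} is proved in Section \ref{sec:main}, where the dependence of $\phi_p$ on $p$ takes the place of kernel estimates. The lower bound is proved in Section \ref{sec:OU}, and Section \ref{sec:appl} completes the proof of Theorem \ref{thm:intro}. An interpolation lemma is deferred to the Appendix.

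\section{Contraction semigroups and the critical angle}\label{sec:setting}

Let $(X,\mu)$ be a $\sigma$-finite measure space and $L^p=L^p(X,\mu;\mathbb C)$. We use the bilinear pairing $\lb f,g\rb=\int fg\,d\mu$, and write $S\tp$ for the transpose of an operator $S$ and $\|S\|_p$ for its norm on $L^p$. The following is assumed throughout.

\begin{assumption}\label{ass}
The operator $-A$ generates a $C_0$-semigroup on $L^2$ which is contractive for the norms of $L^1$ and $L^\infty$. There is $\phi_2\in[0,\frac\pi2)$ such that, for every $1<p<\infty$, the semigroup is analytic and contractive on $L^p$ in the sector $\Sigma_{\pi/2-\phi_p}$, where $\phi_p\in[0,\frac\pi2)$ is defined by
\begin{equation}\label{eq:angle}
\cos\phi_p=\frac{2\sqrt{p-1}}p\cos\phi_2 .
\end{equation}
\end{assumption}

\begin{example}
Every symmetric contraction semigroup satisfies Assumption \ref{ass} with $\phi_2=0$ \cite{LP,Kri,HKV}. Every Ornstein-Uhlenbeck semigroup on a Banach space which is analytic on $L^2$ of its invariant measure, as in \cite{NP}, satisfies it as well, and then $\phi_p$ is the angle of sectoriality of $A$ on $L^p$ \cite{CFMP,MN}.
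\end{example}

The assumption passes, with the same $\phi_2$, to $tA$ for $t>0$, to $A\tp$, and to $\bar A:f\mapsto\overline{A\bar f}$. We fix $1<p<\infty$, $p\ne2$, and put
$$\phi:=\phi_p=\phi_{p'}>\phi_2,\qquad \nu:=\big|\tfrac1p-\tfrac12\big|,\qquad A_n:=2^{-n}A,\qquad R_n:=(I+A_n)^{-1}.$$
Implicit constants depend only on $\phi_2$, the exponents, and the cut-off functions. We use three known facts.

\begin{enumerate}[\rm(F1)]
\item In $L^2$, the part of $A$ in the closure of its range has a bounded $H^\infty(\Sigma_\theta)$-calculus for all $\theta>\phi_2$ \cite[Corollary 7.1.17]{Haa}. This defines $m(A)$ on $L^2$ for $m\in H^\infty(\Sigma_\phi)$; we put $m(A)=0$ on the kernel of $A$. The convention is harmless, as the ergodic projection onto the kernel is contractive on $L^p$.

\item There is a positive $C_0$-semigroup $(S_t)_{t\geq0}$ on $L^2$, contractive on $L^1$ and $L^\infty$, with $|e^{-tA}f|\le S_t|f|$ \cite{Kip,Tag}. Thus $K_n:=\int_0^\infty e^{-t}S_{2^{-n}t}\,dt$ satisfies $|R_nf|\le K_n|f|$. By the maximal ergodic theorem \cite[Theorem VIII.7.7]{DS}, $\|\sup_nK_n\tp|h|\|_q\lesssim\|h\|_q$ for $1<q<\infty$.

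\item For $1<q<\infty$ and $\theta>\frac\pi2$ one has $\|m(A)\|_q\lesssim_\theta\|m\|_{H^\infty(\Sigma_\theta)}$ \cite{Cow,Duo}. By randomisation, with $\kappa(\lambda):=\lambda/(1+\lambda)^2$,
\begin{equation}\label{eq:LP}
\Big\|\Big(\sum_{n\in\Z}|\kappa^k(A_n)f|^2\Big)^{1/2}\Big\|_q\lesssim\|f\|_q,\qquad k=1,2,3.
\end{equation}
\end{enumerate}

The boundary semigroup
$$T_t:=\exp(ite^{i\phi}A),\qquad t\ge0,$$
is a $C_0$-semigroup of contractions on $L^p$. If $\phi_q<\phi$, it is bounded analytic on $L^q$, so that
\begin{equation}\label{eq:decay}
\|T_t\kappa^2(A)\|_q\lesssim(1+t)^{-2}.
\end{equation}
For $b\in L^\infty(\R)$ supported in $[\frac12,2]$ we define the operators
$$C_\pm(b,A):=\frac1{2\pi i}\int b(r)(r-e^{\mp i\phi}A)^{-1}dr$$
on $L^2$. Put $\wh b(t)=\frac1{2\pi}\int b(r)e^{-itr}dr$ and $e_\sigma(r)=e^{i\sigma r}$. By \eqref{eq:decay} with $q=2$ and Fubini's theorem,
\begin{equation}\label{eq:time}
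C_-(b,A)f=\int_0^\infty\wh b(t)\,T_tf\,dt,\qquad f\in\kappa^2(A)L^2 .
\end{equation}
Complex conjugation turns $C_+(b,A)$ into $-C_-(\bar b,\bar A)$. It will therefore always suffice to treat the lower sign.

Let $M_p=M_{p'}$ be the algebra of Fourier multipliers of $L^p(\R)$; recall that $\|b\|_{M_p}\le\|\wh b\|_1$. For an interval $I$, let $M_p(I)$ be the Banach algebra of restrictions to $I$, with the quotient norm. By scaling,
\begin{equation}\label{eq:C1}
\|b\|_{M_p(I)}\lesssim\sup_I|b|+|I|\sup_I|b'|.
\end{equation}
We set
$$\|b\|_{p,\ell}:=\sup_{|I|=1/\ell}\|b\|_{M_p(I)}.$$
Fix $\psi$ with $\wh\psi\in C_{\rm c}^\infty(-\frac18,\frac18)$ even and non-negative, and with $\int\psi^3=1$. Then $\psi>0$ on $[-1,1]$. A smooth partition of unity and \eqref{eq:C1} give
\begin{equation}\label{eq:window}
\|b\|_{p,\ell}\eqsim\sup_{r\in\R}\|\psi(\ell(\cdot-r))b\|_{M_p},\qquad
\|b\|_{p,\ell'}\lesssim\|b\|_{p,\ell}\ \hbox{ if }\ell'\gtrsim\ell .
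\end{equation}
In particular $\|k*b\|_{p,\ell}\lesssim\|k\|_1\|b\|_{p,\ell}$. Finally, let $\wh{\Delta_jb}(t)=\chi(2^{-j}|t|)\wh b(t)$ for $j\ge1$ and $\Delta_0=I-\sum_{j\ge1}\Delta_j$. With $b_t^\pm$ as in \eqref{eq:b}, we define
\begin{equation}\label{eq:cj}
c_j(m,t):=\max_\pm\|\Delta_jb_t^\pm\|_{p,2^{j/2}}.
\end{equation}
Since $\chi=1$ near $r=1$, we have $\|m\|_\infty\le\sup_t\sum_jc_j(m,t)$.

\section{Reduction to a single dyadic piece}\label{sec:local}

Littlewood-Paley theory asks for a square function estimate for the dyadic pieces of $m(A)$. We show that an $\ell^p$-sum of norms is enough.

\begin{proposition}\label{prop:local}
Let $p>2$, $m\in H^\infty(\Sigma_\phi)$, $g\in L^2\cap L^p$, and $g_n:=\kappa^3(A_n)g$. Then
$$\|m(A)g\|_p\lesssim\|m\|_\infty\|g\|_p+\sum_\pm\int_\R\Big(\sum_{n\in\Z}\|C_\pm(e_\sigma b^\pm_{2^n},A_n)g_n\|_p^p\Big)^{1/p}\frac{d\sigma}{(1+|\sigma|)^3}.$$
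\end{proposition}

The proof splits the square function into a weighted $L^2$-term and an $\ell^p$-sum, in the spirit of the Burkholder-Rosenthal inequality \cite{Bur}. In this section $p>2$ and $s:=(p/2)'$, so that $\frac1{2s}+\frac1p=\frac12$.

\begin{lemma}\label{lem:comm}
Let $K$ be a positive contraction on $L^1$ and $L^\infty$, and let $R$ be a linear operator with $|Rf|\le K|f|$. If $0\le w\in L^s$ and $a=\sqrt w$, then
$$\|[a,R]\|_{L^p\to L^2}^{2s}\lesssim\|w\|_s^s-\|\tfrac12(w+K\tp w)\|_s^s.$$
\end{lemma}

\begin{proof}
By density it suffices to estimate $\lb[a,R]f,g\rb$ when $a,f,g$ take constant values $a_i,f_i,g_i$ on finitely many disjoint sets $F_i$ of finite measure, and vanish elsewhere. The numbers $k_{ij}:=\lb K\one_{F_j},\one_{F_i}\rb$ satisfy $\sum_ik_{ij}\le\mu(F_j)$ and $\sum_jk_{ij}\le\mu(F_i)$. By H\"older's inequality,
$$|\lb[a,R]f,g\rb|\le\sum_{i,j}k_{ij}|a_i-a_j||f_j||g_i|\le\Big(\sum_{i,j}k_{ij}|a_i-a_j|^{2s}\Big)^{1/2s}\|f\|_p\|g\|_2.$$
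For $y\in X$, let $Z$ be a random variable equal to $w(y)$ with probability $\frac12$, to $a_i^2$ with probability $\frac12K\tp\one_{F_i}(y)$, and to $0$ otherwise. For $u,v\ge0$ one has $u^s-v^s-sv^{s-1}(u-v)\gtrsim(u^{s/2}-v^{s/2})^2$. Taking $u=Z$ and $v=\E Z$, we obtain
$$\E Z^s-(\E Z)^s\gtrsim\operatorname{Var}(Z^{s/2})\ge\frac14\sum_iK\tp\one_{F_i}(y)\,|a_i^s-a(y)^s|^2.$$
Here $\E Z=\frac12(w+K\tp w)(y)$ and $\E Z^s=\frac12(w^s+K\tp w^s)(y)$. Now integrate over $y$, and use $\int K\tp w^s\,d\mu\le\|w\|_s^s$ and $|a_i-a_j|^s\le|a_i^s-a_j^s|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
{\em Step 1.} Let $\lambda\in\Sigma_\phi$ and $\lambda_n=2^{-n}\lambda$. Cauchy's formula for $\zeta\mapsto4\kappa(\lambda/\zeta)m(\zeta)$ gives
$$m(\lambda)=\sum_{n\in\Z}\frac1{2\pi i}\int_{\partial\Sigma_\phi}\chi(|\zeta|)m(2^n\zeta)\frac{4\kappa(\lambda_n/\zeta)}{\zeta-\lambda_n}\,d\zeta.$$
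Put $\omega(\lambda):=\kappa^4(\lambda)(1+\lambda/2)^{-1}$ and fix $\frac\pi2<\theta<\pi-\phi$. For $\zeta\in\partial\Sigma_\phi$ with $\frac12\le|\zeta|\le2$, the function
$$\lambda\mapsto\frac{4\kappa(\lambda/\zeta)-\omega(\lambda)/\omega(\zeta)}{\zeta-\lambda}$$
is holomorphic on $\Sigma_\theta$ and uniformly $O(\min\{|\lambda|,|\lambda|^{-1}\})$ there. Replacing $4\kappa(\lambda_n/\zeta)$ by $\omega(\lambda_n)/\omega(\zeta)$ thus changes $m$ by a function $m_0$ with $\|m_0\|_{H^\infty(\Sigma_\theta)}\lesssim\|m\|_\infty$. The new series converges boundedly on sectors smaller than $\Sigma_\phi$. By (F1), strongly on $L^2$,
$$m(A)=m_0(A)+\sum_n\omega(A_n)(M_n^--M_n^+),\qquad M_n^\pm:=C_\pm\big(b^\pm_{2^n}/\omega(e^{\pm i\phi}\cdot),A_n\big).$$
The term $m_0(A)$ is covered by (F3). It remains to estimate finite sums with the lower sign, which we drop from the notation.

\smallskip
{\em Step 2.} We have $\omega(A_n)M_ng=\kappa(A_n)R_{n+1}M_ng_n$. By duality and \eqref{eq:LP} for $A\tp$,
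$$\Big\|\sum_n\omega(A_n)M_ng\Big\|_p^2\lesssim\Big\|\sum_n|R_{n+1}M_ng_n|^2\Big\|_{p/2}=\sup_h\sum_n\int h\,|R_{n+1}M_ng_n|^2d\mu,$$
where $h\ge0$ is bounded and $\|h\|_s=1$. Fix $h$, and put $w_n:=K_{n+1}\tp h$ and $a_n:=\sqrt{w_n}$. Since $|R_{n+1}f|^2\le K_{n+1}|f|^2$, the last sum is at most
\begin{equation}\label{eq:split}
\sum_n\|a_nM_ng_n\|_2^2\le2\sum_n\|M_n(a_ng_n)\|_2^2+2\sum_n\|[a_n,M_n]g_n\|_2^2.
\end{equation}
As $\|M_n\|_2\lesssim\|m\|_\infty$, (F2) and \eqref{eq:LP} bound the first term on the right by a multiple of
$$\|m\|_\infty^2\,\big\|\sup_nw_n\big\|_s\,\Big\|\sum_n|g_n|^2\Big\|_{p/2}\lesssim\|m\|_\infty^2\|g\|_p^2.$$

\smallskip
{\em Step 3.} The resolvent identity reads $K_n=\frac12(I+K_n)K_{n+1}$, so $w_{n-1}=\frac12(w_n+K_n\tp w_n)$. By Lemma \ref{lem:comm}, the numbers $\delta_n:=\|[a_n,R_n]\|_{L^p\to L^2}$ satisfy
\begin{equation}\label{eq:telescope}
\sum_n\delta_n^{2s}\lesssim\sum_n\big(\|w_n\|_s^s-\|w_{n-1}\|_s^s\big)\le1.
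\end{equation}
For $\zeta=re^{-i\phi}$ let
$$V_\zeta:=((1+\zeta)R_n-I)^{-1}=(1+\zeta)(\zeta-A_n)^{-1}-I.$$
Since $a_n$ is bounded, we have $[a_n,(\zeta-A_n)^{-1}]=-V_\zeta[a_n,R_n]V_\zeta$ on $L^2$, that is,
$$[a_n,(r-e^{i\phi}A_n)^{-1}]=-(1+\zeta)V_\zeta[a_n,R_n](r-e^{i\phi}A_n)^{-1}+e^{-i\phi}V_\zeta[a_n,R_n].$$
Because $\phi>\phi_2$, the factor $V_\zeta$ is a smooth $\mathscr L(L^2)$-valued function of $r>0$, with bounds independent of $n$. Multiplying by a cut-off and using Fourier inversion, we can write
$$\frac{(1+\zeta)V_\zeta}{\omega(\zeta)}=\int_\R e^{i\sigma r}W_\sigma\,d\sigma\quad(\tfrac12\le r\le2),\qquad\|W_\sigma\|_2\lesssim(1+|\sigma|)^{-3}.$$
Integrating the commutator identity against $b_{2^n}(r)/\omega(\zeta)$ now gives
$$\|[a_n,M_n]g_n\|_2\lesssim\delta_n\Big(\int_\R\|C(e_\sigma b_{2^n},A_n)g_n\|_p\frac{d\sigma}{(1+|\sigma|)^3}+\|m\|_\infty\|g_n\|_p\Big).$$
We insert this in \eqref{eq:split} and apply H\"older's inequality with \eqref{eq:telescope}, and then Minkowski's inequality. Since $\sum_n\|g_n\|_p^p\lesssim\|g\|_p^p$ by \eqref{eq:LP}, the proposition follows.
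\end{proof}

\section{The weak type estimate}\label{sec:weak}

The first consequence requires no regularity on the boundary.

\begin{theorem}\label{thm:weak}
Let Assumption \ref{ass} hold and let $m\in H^\infty(\Sigma_{\phi_p})$. If $1<p<2$, then
$$\|m(A)f\|_{L^{p,\infty}}\lesssim\|m\|_\infty\|f\|_p,\qquad f\in L^2\cap L^p.$$
If $2<p<\infty$, then $\|m(A)g\|_p\lesssim\|m\|_\infty\,\mu(F)^{1/p}$ whenever $|g|\le\one_F$ and $\mu(F)<\infty$.
\end{theorem}

\begin{proof}
The first assertion follows from the second, applied to $A\tp$ and $p'$ with $F=\{|m(A)f|>\lambda\}$. So let $p>2$. Choose $p_0$ with $\max\{2,p-1\}<p_0<p$, and define $p_1\in(p,\infty)$ by $\frac1{p_1}+\frac{p-1}{p_0}=1$.

Let $u\in L^2\cap L^\infty$, $f=\kappa^2(A)u$, and $k\in C_{\rm c}[0,\infty)$. The function $y(t):=\int_t^\infty k(\tau)T_{\tau-t}f\,d\tau$ solves $-y'=ie^{i\phi}Ay+kf$ in $L^p$. As $ie^{i\phi}A$ is dissipative in $L^p$,
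$$-\frac d{dt}\|y(t)\|_p^p\le p|k(t)|\int|f||y(t)|^{p-1}d\mu\le p|k(t)|\,\|f\|_{p_1}\|y(t)\|_{p_0}^{p-1}.$$
Since $\phi_{p_0}<\phi$, \eqref{eq:decay} and Young's inequality give $\|y\|_{L^p(\R_+;L^{p_0})}\lesssim\|k\|_p\|u\|_{p_0}$. Integrating over $t>0$ and using H\"older's inequality, we find
$$\Big\|\int_0^\infty k(t)T_t\kappa^2(A)u\,dt\Big\|_p^p\lesssim\|k\|_p^p\,\|u\|_{p_1}\|u\|_{p_0}^{p-1}.$$
By truncation and Fatou's lemma, this holds for all bounded continuous $k\in L^p(\R_+)$.

We apply it to $A_n$, with $u_n=\kappa(A_n)g$ and $k=(e_\sigma b^-_{2^n})^\wedge$. The Hausdorff-Young inequality gives $\|k\|_p\lesssim\|m\|_\infty$. By \eqref{eq:time}, H\"older's inequality, and \eqref{eq:LP},
\begin{align*}
\sum_n\|C_-(e_\sigma b_{2^n}^-,A_n)g_n\|_p^p
&\lesssim\|m\|_\infty^p\Big(\sum_n\|u_n\|_{p_1}^{p_1}\Big)^{\frac1{p_1}}\Big(\sum_n\|u_n\|_{p_0}^{p_0}\Big)^{\frac{p-1}{p_0}}\\
&\lesssim\|m\|_\infty^p\|g\|_{p_1}\|g\|_{p_0}^{p-1}\le\|m\|_\infty^p\,\mu(F).
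\end{align*}
Proposition \ref{prop:local} completes the proof.
\end{proof}

\begin{remark}
By Marcinkiewicz interpolation and duality, Theorem \ref{thm:weak} contains the bounded $H^\infty$-calculus of \cite{CD1,CD2} on all sectors larger than $\Sigma_{\phi_p}$.
\end{remark}

\section{The multiplier theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Let Assumption \ref{ass} hold, let $1<p<\infty$, $p\ne2$, and let $m\in H^\infty(\Sigma_{\phi_p})$. Then
$$\|m(A)\|_p\lesssim\sup_{t>0}\sum_{j\ge0}c_j(m,t).$$
\end{theorem}

If $\wh\beta$ is integrable and supported in $\R_+$, we write $\beta[T]:=\int_0^\infty\wh\beta(t)T_t\,dt$. The map $\beta\mapsto\beta[T]$ is multiplicative. Our first lemma is a standard transference estimate (cf.\ \cite{HaaTr}).

\begin{lemma}\label{lem:transfer}
If $\wh\beta\in L^1$ is supported in $[u,64u]$ for some $u>0$, then $\|\beta[T]\|_p\le64\|\beta\|_{M_p}$.
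\end{lemma}

\begin{proof}
With $F(t):=\one_{[0,64u]}(t)T_tf$ we have
$$\beta[T]f=\frac1u\int_0^uT_\tau\Big(\int\wh\beta(t)F(t-\tau)\,dt\Big)d\tau.$$
By Fubini's theorem, the inner integral has norm at most $\|\beta\|_{M_p}(64u)^{1/p}\|f\|_p$ in $L^p(\R;L^p)$. Apply H\"older's inequality in $\tau$.
\end{proof}

For $\ell\ge1$ and $r\in\R$, let $\psi_r:=\psi(\ell(\cdot-r))$ and
$$P_r:=(e_{\ell^2}\psi_r)[T]=\int\wh\psi(\tau)e^{-i\ell\tau r}\,T_{\ell^2+\ell\tau}\,d\tau.$$
This operator localises to a piece of length $1/\ell$ of the critical ray and then runs the semigroup for a time $\ell^2$. The key lemma says that these pieces behave like disjointly supported functions. The reason is that $\phi_p$ varies with $p$, which forces different pieces to change the size of a function by different factors.

\begin{lemma}\label{lem:decouple}
Let $1<p<\infty$, $p\ne2$. There is $\ell_0=\ell_0(p,\phi_2)$ such that, for all $\ell\ge\ell_0$,
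$$\ell\int_{1/4}^4\|P_rf\|_p^p\,dr\lesssim\|f\|_p^p,\qquad f\in L^p.$$
\end{lemma}

\begin{proof}
{\em Step 1.} We first use a holomorphic window. Put
$$\rho(t):=\frac{t^{\ell^2-1}e^{-t}}{\Gamma(\ell^2)},\qquad Q_r:=\int_0^\infty\rho(t)e^{-itr}T_t\,dt,\qquad G(\tau):=\ell\rho(\ell^2+\ell\tau).$$
For $\tau>-\ell$ we have $G(\tau)=G(0)(1+\tau/\ell)^{\ell^2-1}e^{-\ell\tau}$. By Stirling's formula, $G$ tends to the standard normal density in $C^\infty[-1,1]$ as $\ell\to\infty$, and
\begin{equation}\label{eq:G}
G(\tau)\lesssim\exp(-c\min\{\tau^2,\ell|\tau|\})
\end{equation}
with an absolute constant $c>0$.

Let $L=\lceil8\ell\rceil$ and $D(w)=\sum_{k=0}^{L-1}e^{-kw}$. Then
\begin{equation}\label{eq:D}
|D(w)|\lesssim e^{L|\Re w|}\min\{\ell,\dist(\Im w,2\pi\Z)^{-1}\}.
\end{equation}
Write $\ell^{-1}D(w)^2=\sum_kd_ke^{-kw}$, so that $d_k=(k+1)/\ell$ for $0\le k<L$. Fix $\vartheta\in[0,1)$ and consider
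\begin{equation}\label{eq:W}
W(\zeta):=\sum_kd_ke^{-k\zeta}Q_{(k+\vartheta)/\ell}=\int_0^\infty\rho(z)\,e^{-iz\vartheta/\ell}\,\ell^{-1}D(\zeta+iz/\ell)^2\,T_z\,dz.
\end{equation}

\smallskip
{\em Step 2.} By \eqref{eq:angle}, near our exponent $p\ne2$ the angle $\phi_p$ is a smooth function of $1/p$, with derivative $\phi'\ne0$. Let $\delta:=1/(\ell\phi')$ and $1/p_\pm:=1/p\pm\delta$. Then
$$\varepsilon_\pm:=\phi_{p_\pm}-\phi=\pm\ell^{-1}+O(\ell^{-2}).$$
We claim that, for large $\ell$,
\begin{equation}\label{eq:claim}
\|W(\zeta)\|_{p_\pm}\lesssim1\qquad\hbox{if }\Re\zeta=\pm1.
\end{equation}
On $L^2$, the function $z\mapsto T_z$ is bounded and holomorphic in a fixed sector around $\R_+$. The scalar factor in \eqref{eq:W} decays exponentially in a fixed sector too. We may therefore rotate the path of integration to
$$z=(\ell^2+\ell\tau)e^{i\varepsilon_\pm},\qquad\tau>-\ell.$$
On this ray $T_z=\exp(i|z|e^{i\phi_{p_\pm}}A)$ is a contraction on $L^{p_\pm}$. For $\Re\zeta=\pm1$, the point $w=\zeta+iz/\ell$ satisfies
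$$\Re w=\pm1-(\ell+\tau)\sin\varepsilon_\pm=O\Big(\frac{1+|\tau|}\ell\Big),\qquad\Im w=\Im\zeta+(\ell+\tau)\cos\varepsilon_\pm.$$
Moreover, $|\rho(z)|/\rho(|z|)=e^{|z|(1-\cos\varepsilon_\pm)}$ and $|e^{-iz\vartheta/\ell}|$ are both $e^{O(1+|\tau|)}$. By \eqref{eq:D}, for some $C$ independent of $\ell$,
$$\|W(\zeta)\|_{p_\pm}\lesssim\int_{-\ell}^\infty G(\tau)\,e^{C|\tau|}\,\Big[\ell^{-1}\min\{\ell,\dist(\Im w,2\pi\Z)^{-1}\}^2\Big]\,d\tau.$$
The expression in brackets has integral $O(1)$ over every $\tau$-interval of length one. Thus \eqref{eq:claim} follows from \eqref{eq:G} as soon as $c\ell\ge2C$.

\smallskip
{\em Step 3.} By \eqref{eq:claim} and Lemma \ref{lem:interp} of the Appendix, whose constant does not depend on $\delta$,
$$\sum_kd_k^p\|Q_{(k+\vartheta)/\ell}f\|_p^p\lesssim\|f\|_p^p.$$
Integration over $\vartheta$ gives
\begin{equation}\label{eq:Q}
\ell\int_{1/8}^8\|Q_rf\|_p^p\,dr\lesssim\|f\|_p^p.
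\end{equation}
By Step 1 we can write $\wh\psi(\tau)=G(\tau)\int h(\sigma)e^{-i\sigma\tau}d\sigma$ with $|h(\sigma)|\lesssim(1+|\sigma|)^{-3}$, uniformly in $\ell$. Hence
$$P_r=\int h(\sigma)\,e^{i\ell^2(r+\sigma/\ell)}\,Q_{r+\sigma/\ell}\,d\sigma.$$
We conclude by Minkowski's inequality, using \eqref{eq:Q} for $|\sigma|\le\ell/8$ and $\|Q_r\|_p\le1$ for $|\sigma|>\ell/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By transposition we may assume $p>2$. Let $b\in L^\infty$ be supported in $[\frac12,2]$, and let $f\in\kappa^2(A)(L^2\cap L^p)$. We will show that
\begin{equation}\label{eq:single}
\|C_-(e_\sigma b,A)f\|_p\lesssim(1+|\sigma|)\sum_{j\ge0}\|\Delta_jb\|_{p,2^{j/2}}\,\|f\|_p.
\end{equation}
Applied to $A_n$, $b_{2^n}^-$, and $g_n$, this proves the theorem, in view of Proposition \ref{prop:local} and the estimate $\sum_n\|g_n\|_p^p\lesssim\|g\|_p^p$.

By \eqref{eq:time}, with convergence in $L^2$,
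$$C_-(e_\sigma b,A)f=\sum_{j\ge0}\int_0^\infty\wh{\Delta_jb}(t-\sigma)\,T_tf\,dt.$$
Let $C_0$ be a large constant. The terms with $2^j\le C_0(1+|\sigma|)$ contribute $O((1+|\sigma|)\|b\|_\infty\|f\|_p)$, which is admissible. For any other $j$, put $\ell:=2^{j/2-2}$. The $j$-th term equals $\beta[T]f$, where
$$\wh\beta(t):=\chi(2^{-j}(t-\sigma))\,\wh b(t-\sigma)$$
is supported in $[4\ell^2,64\ell^2]$. The function $\beta$ arises from $\Delta_jb$ by a modulation and a convolution with a kernel of bounded $L^1$-norm, and from $b$ by a modulation and a convolution with a Schwartz function at scale $2^{-j}$. Therefore
\begin{equation}\label{eq:beta}
\|\beta\|_{p,\ell}\lesssim\|\Delta_jb\|_{p,2^{j/2}},\qquad|\beta(x)|\lesssim\|b\|_\infty\big(1+\ell^2\dist(x,[\tfrac12,2])\big)^{-10}.
\end{equation}
Let $\beta_r:=e_{-2\ell^2}\psi_r\beta$. Its Fourier transform is supported in $[\ell^2,64\ell^2]$. From $\ell\int\psi_r^3\,dr=1$ we obtain
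$$\beta[T]=\ell\int_\R P_r\,\beta_r[T]\,P_r\,dr.$$
For $r\notin[\frac14,4]$, \eqref{eq:beta} gives
$$\|\wh{\beta_r}\|_1\lesssim\ell\|\beta_r\|_2\lesssim\ell^{-2}(1+|r|)^{-3}\|b\|_\infty.$$
These $r$ contribute an operator of norm $O(\ell^{-1}\|b\|_\infty)$, which is summable in $j$.

For the remaining $r$ we use Lemma \ref{lem:transfer} and \eqref{eq:window}, and then Lemma \ref{lem:decouple} both for $A$ on $L^p$ and for $A\tp$ on $L^{p'}$. For $g\in L^{p'}$ this gives
\begin{align*}
\ell\int_{1/4}^4|\lb\beta_r[T]P_rf,P_r\tp g\rb|\,dr
&\lesssim\|\beta\|_{p,\ell}\Big(\ell\int_{1/4}^4\|P_rf\|_p^p\,dr\Big)^{\frac1p}\Big(\ell\int_{1/4}^4\|P_r\tp g\|_{p'}^{p'}\,dr\Big)^{\frac1{p'}}\\
&\lesssim\|\Delta_jb\|_{p,2^{j/2}}\|f\|_p\|g\|_{p'}.
\end{align*}
Summation over $j$ yields \eqref{eq:single}.
\end{proof}

\section{The classical Ornstein-Uhlenbeck operator}\label{sec:OU}

In this section $\phi_2=0$, so that $\sin\phi=2\nu$. On functions of one coordinate, the classical Ornstein-Uhlenbeck operator on $\R^d$ or on Wiener space is a multiple of $N$. The necessary conditions for $N$ proved here and in the next section therefore hold in every dimension.

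\begin{theorem}\label{thm:nec}
Let $m\in H^\infty(\Sigma_\phi)$ and $M:=\sup_{t>0}\|m(tN)\|_p$. Then $\|m\|_\infty\le M$, and $c_j(m,t)\lesssim M$ for all $j\ge0$ and $t>0$. This remains true if $\chi$ in \eqref{eq:b} is replaced by any function in $C_{\rm c}^\infty(\frac12,2)$.
\end{theorem}

Together with Theorem \ref{thm:main}, this proves Theorem \ref{thm:two-sided}. The passage to a translation invariant operator in the first step follows an idea of \cite{HMM}.

\begin{proof}
By duality we may assume $p<2$, and by conjugation it suffices to treat $b_t^-$.

\smallskip
{\em Step 1.} For $v>0$, the map $\xi\mapsto v(\xi^2+\frac14)$ takes the strip $|\Im\xi|<\nu$ into $\Sigma_\phi$, and these images cover $\Sigma_\phi$. Put $F_v(\xi):=m(v(\xi^2+\frac14))$. We claim that
\begin{equation}\label{eq:strip}
\|F_v(\cdot+iy)\|_{M_p}\le M,\qquad|y|\le\nu.
\end{equation}
In particular, this gives $\|m\|_\infty\le M$.

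Under the substitution $x=-n+u/n$, the measure $\gamma$ becomes a multiple of $\varrho_n(u)\,du$ with $\varrho_n(u)=\exp(u-u^2/2n^2)$, and
$$H_n:=\varrho_n^{1/2}\,n^{-2}N\,\varrho_n^{-1/2}=-\partial_u^2+\tfrac14(1-u/n^2)^2-\tfrac1{2n^2}\quad\hbox{on }L^2(\R).$$
On $C_{\rm c}^\infty(\R)$, hence in the strong resolvent sense, $H_n$ converges to $H=-\partial_u^2+\frac14$. As $m$ is bounded, and continuous near the spectrum of $H$, it follows that $m(vH_n)\to m(vH)$ strongly.

The definition of $M$ says that $\varrho_n^\nu m(vH_n)\varrho_n^{-\nu}$ has norm at most $M$ on $L^p(\R)$. Testing against pairs of functions in $C_{\rm c}^\infty(\R)$, we get the same bound for $e^{\nu u}m(vH)e^{-\nu u}$, which is the Fourier multiplier with symbol $F_v(\cdot+i\nu)$. Since $F_v$ is even, \eqref{eq:strip} holds for $y=\pm\nu$. The Poisson formula for the strip gives it for $|y|<\nu$.

\smallskip
{\em Step 2.} Fix $t>0$, and put $U(w):=m(te^{-i\phi}w)$ and $U_y(r):=U(r+iy)$. We show that, for small $\varepsilon>0$,
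\begin{equation}\label{eq:inside}
\|\chi U_\varepsilon\|_{p,\varepsilon^{-1/2}}\lesssim M.
\end{equation}
Let $c=\frac12\cos\phi$ and $\xi_0=\frac12e^{-i\phi}=c-i\nu$. Then
$$(\xi_0+z)^2+\tfrac14=e^{-i\phi}(c+z+e^{i\phi}z^2).$$
Let $z\mapsto z+E(z)$ be the local inverse of $z\mapsto z+e^{i\phi}z^2$ at $0$, so that $E(z)=O(z^2)$. By \eqref{eq:C1} there is $\eta>0$ such that, for small $y>0$,
$$\|E(\cdot+iy)\|_{M_p(I)}\le y/2,\qquad I:=[-\eta\sqrt y,\eta\sqrt y].$$
Let $r_0\in[\frac14,4]$ and $v=tr_0/c$. For $z=x+iy$ with $x\in I$,
$$U\Big(r_0+\frac{r_0}cz\Big)=F_v(\xi_0+z+E(z))=\sum_{k\ge0}\frac{F_v^{(k)}(\xi_0+z)}{k!}E(z)^k.$$
By \eqref{eq:strip} and Cauchy's formula, $\|F_v^{(k)}(\xi_0+iy+\cdot)\|_{M_p}\le Mk!\,y^{-k}$. So the sum has norm at most $2M$ in $M_p(I)$. Taking $y=c\varepsilon/r_0$ and using \eqref{eq:window}, we obtain \eqref{eq:inside}.

\smallskip
{\em Step 3.} From $\partial_yU_y=i\partial_rU_y$ and an integration by parts,
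$$\wh{b_t^-}(\tau)=e^{\varepsilon\tau}\wh{\chi U_\varepsilon}(\tau)+i\int_0^\varepsilon e^{y\tau}\wh{\chi'U_y}(\tau)\,dy.$$
For large $j$, take $\varepsilon=2^{-j}$ and multiply by $\chi(2^{-j}|\tau|)$. The first term then corresponds to the convolution of $\chi U_\varepsilon$ with a kernel of bounded $L^1$-norm, and is controlled by \eqref{eq:inside}. The second is $O(2^{-j}M)$ on a set of measure $O(2^j)$, so it corresponds to a multiplier of norm $O(M)$. For bounded $j$, simply use $\|\wh{\Delta_jb_t^-}\|_1\lesssim\|m\|_\infty$.
\end{proof}

\begin{corollary}\label{cor:Dini}
Let $m$ and $M$ be as above, and put
$$\Omega(h):=\sup_{t>0}\,\sup_{0\le x\le h}\|m(te^xN)-m(tN)\|_p.$$
If $-A$ generates any symmetric contraction semigroup, then
$$\|m(A)\|_p\lesssim M+\int_0^1\Omega(h)\,\frac{dh}h.$$
\end{corollary}

\begin{proof}
Let $j\ge1$, $h=2^{-j}$, and $m_h:=\frac1h\int_0^hm(e^x\cdot)\,dx$. Theorem \ref{thm:nec} gives $c_j(m-m_h,t)\lesssim\Omega(h)$. For every $b$ we have $\Delta_jb=k_j*\Delta_jb'$ with $\|k_j\|_1\lesssim h$. Apply Theorem \ref{thm:nec} to $m_h$ with cut-off $\chi'$, and to $\lambda m_h'(\lambda)=(m(e^h\lambda)-m(\lambda))/h$ with cut-off $\chi(r)/r$. This gives $c_j(m_h,t)\lesssim hM+\Omega(h)$. Now use Theorem \ref{thm:main}.
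\end{proof}

\section{H\"ormander conditions, imaginary powers, and the wave group}\label{sec:appl}

We begin with the optimal smoothness in the Besov scale. The cases $q=2$ and $q=\infty$ give Theorem \ref{thm:intro}(ii) and its optimality.

\begin{theorem}\label{thm:Besov}
Let $1\le q\le\infty$ and $\alpha>0$, and put
$$\alpha_0:=\max\Big\{\frac1q,\ \frac12\Big(\frac1q+\Big|\frac1p-\frac12\Big|\Big)\Big\},\qquad
\|m\|_{\alpha,q}:=\|m\|_\infty+\sup_{t>0,\,\pm}\|b_t^\pm\|_{B^\alpha_{q,1}}.$$
\begin{enumerate}[\rm(i)]
\item If $\alpha\ge\alpha_0$, then $\|m(A)\|_p\lesssim\|m\|_{\alpha,q}$ for all $m\in H^\infty(\Sigma_\phi)$.
\item If $\alpha<\alpha_0$ and $\phi_2=0$, there is $m\in H^\infty(\Sigma_\phi)$ with $\|m\|_{\alpha,q}<\infty$ such that $m(N)$ is unbounded on $L^p(\R,\gamma)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i): Let $\ell=2^{j/2}$ and $\beta=\psi_r\Delta_jb$, so that $\wh\beta$ is supported in $|t|\lesssim2^j$. A smooth cut-off to these frequencies maps $L^\infty$ to $M_2$ with norm $O(1)$, and $L^2$ to $M_1$ with norm $O(2^{j/2})$. By interpolation, $\|\beta\|_{M_p}\lesssim2^{j\nu}\|\beta\|_{1/\nu}$.

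If $\frac1q\ge\nu$, Bernstein's inequality bounds this by $2^{j/q}\|\Delta_jb\|_q$. If $\frac1q<\nu$, H\"older's inequality bounds it by $2^{j\nu}\ell^{1/q-\nu}\|\Delta_jb\|_q$. In both cases $\|\Delta_jb\|_{p,\ell}\lesssim2^{j\alpha_0}\|\Delta_jb\|_q$, and Theorem \ref{thm:main} applies.

\smallskip
(ii): Suppose not. The norm $\|\cdot\|_{\alpha,q}$ is complete and invariant under dilations. By the closed graph theorem and Theorem \ref{thm:nec}, we then have $\sup_jc_j(m,1)\lesssim\|m\|_{\alpha,q}$ for all $m$.

Let $L$ be a power of $2$, let $0<\delta\le1/L$, and put $u=L/\delta\le\delta^{-2}$. With the Rudin-Shapiro signs, the polynomial $P(z)=L^{-1/2}\sum_{n=L}^{2L-1}\pm z^n$ satisfies $|P(z)|+L^{-1}|zP'(z)|\lesssim|z|^L$ on the closed unit disc. Define
$$\beta(w):=\psi((w-1)/\delta)\,P(e^{iw/\delta}),\qquad m(\lambda):=\beta(e^{i\phi}\lambda).$$
By the Paley-Wiener theorem,
\begin{equation}\label{eq:test}
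|\beta(w)|+u^{-1}|\beta'(w)|\lesssim(1+|w-1|/\delta)^{-10},\qquad\Im w\ge0.
\end{equation}
Away from $w=1$, this makes $|\beta(w)|+|w\beta'(w)|$ uniformly bounded. Near $w=1$ we use $\|b\|_{B^\alpha_{q,1}}\lesssim\|b\|_q^{1-\alpha}\|b\|_{W^{1,q}}^\alpha$, valid since $0<\alpha<\alpha_0\le1$. We obtain $\|m\|_{\alpha,q}\lesssim1+u^\alpha\delta^{1/q}$.

Apply the multiplier $\psi((\cdot-1)/\delta)\beta$ to the function with Fourier transform $\psi((\cdot-1)/\delta)$. The result consists of $L$ disjoint translates of one bump function, with coefficients of modulus $L^{-1/2}$. Comparing norms in $L^{\min\{p,p'\}}(\R)$, we get $\|\beta\|_{p,1/\delta}\gtrsim L^\nu$.

On the other hand, $\beta$ is the sum of boundedly many $\Delta_j\beta$, all with $2^j\eqsim u$. By \eqref{eq:test}, $(1-\chi)\beta$ is bounded in $W^{1,2}(\R)\subseteq M_p$. Since $1/\delta\ge\sqrt u$, we conclude that
$$L^\nu\lesssim\|\beta\|_{p,\sqrt u}\lesssim1+\sup_jc_j(m,1)\lesssim1+L^\alpha\delta^{1/q-\alpha}.$$
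Letting first $\delta\to0$ and then $L\to\infty$, we see that $\alpha\ge\frac1q$. Taking $\delta=1/L$, we see that $2\alpha-\frac1q\ge\nu$. Hence $\alpha\ge\alpha_0$, a contradiction.
\end{proof}

Oscillating multipliers have large Besov norms. On the short intervals in \eqref{eq:cj}, however, their phase is essentially linear.

\begin{lemma}\label{lem:osc}
Let $\Phi\in C^\infty(0,\infty)$ be real-valued with $\Phi'\ne0$. Then
$$\sup_{s\in\R}\sum_{j\ge0}\|\Delta_j(\chi e^{is\Phi})\|_{p,2^{j/2}}<\infty.$$
\end{lemma}

\begin{proof}
Let $b=\chi e^{is\Phi}$. Integration by parts gives $|\wh b(t)|\lesssim(1+|t|)^{-2}$ unless $|t|\eqsim|s|$. This disposes of all $j$, except for boundedly many with $2^j\eqsim1+|s|$. For these, let $I$ be an interval of length $2^{-j/2}$ containing a point $r_0$ of the support of $\chi$. The function $e^{-is\Phi'(r_0)r}b(r)$ has derivative $O(2^{j/2})$ on $I$. Modulations preserve the norm of $M_p(I)$, so \eqref{eq:C1} gives $\|b\|_{p,2^{j/2}}\lesssim1$. The same bound follows for $\Delta_jb$.
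\end{proof}

\begin{theorem}\label{thm:wave}
Let Assumption \ref{ass} hold and let $1<p<\infty$, $p\ne2$.
\begin{enumerate}[\rm(i)]
\item For $s\in\R$ we have $\|A^{is}\|_p\lesssim e^{\phi_p|s|}$. For $A=N$ we also have $\|N^{is}\|_p\ge e^{\phi_p|s|}$.
\item The operators $e^{-(s+it)\sqrt A}$ with $s\ge|t|\tan(\phi_p/2)$ are uniformly bounded on $L^p$. For $A=N$, each of the operators with $0\le s<|t|\tan(\phi_p/2)$ is unbounded on $L^p$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i): For $m(\lambda)=\lambda^{is}$, the function $b_t^\pm$ is $\chi(r)e^{is\log r}$ times a constant of modulus at most $e^{\phi|s|}$. Apply Lemma \ref{lem:osc} and Theorem \ref{thm:main}. The lower bound is the inequality $\|m\|_\infty\le M$ of Theorem \ref{thm:nec}.

\smallskip
(ii): Let $z=s+it$ and $m(\lambda)=e^{-z\sqrt\lambda}$. The stated range is $|\arg z|\le(\pi-\phi)/2$. By the semigroup law, it suffices to consider $z$ on the boundary of this sector. Then on one ray the localised boundary values of $m$ have the form $\chi(r)e^{ia\sqrt r}$ with $a\in\R$, and on the other they are uniformly bounded in $C^2$. Lemma \ref{lem:osc} and Theorem \ref{thm:main} apply again.

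For the converse we test on the exponentials $\mathscr E_\xi(x)=e^{\xi x-\xi^2/2}$, as is customary in complex hypercontractivity. Suppose that $m(N)$ is bounded on $L^p$, and that, say, $(\pi-\phi)/2<\arg z\le\pi/2$. The Hermite expansion gives
$$\lb m(N)\mathscr E_\xi,\mathscr E_\eta\rb=e^{\xi\eta}B(\xi\eta),\qquad B(\lambda):=e^{-\lambda}\sum_{k\ge0}m(k)\frac{\lambda^k}{k!}.$$
If $\xi=a+ib$ and $\eta=(p-1)a-ib$, there is equality in H\"older's inequality, so $\|\mathscr E_\xi\|_p\|\mathscr E_\eta\|_{p'}=|e^{\xi\eta}|$. The products $\xi\eta=(p-1)a^2+b^2+i(p-2)ab$ fill the closure of $\Sigma_\phi$. Hence $B$ is bounded there.

Consider $\widetilde B(\lambda):=e^{z\sqrt\lambda}B(\lambda)$. It tends to $0$ along the ray $\arg\lambda=\phi$. For $\lambda>0$ it equals $\E\,e^{-z(\sqrt Y-\sqrt\lambda)}$, where $Y$ is a Poisson variable with mean $\lambda$. This tends to $e^{z^2/8}\ne0$ as $\lambda\to\infty$, by the central limit theorem; uniform integrability follows from $|\sqrt Y-\sqrt\lambda|\le|Y-\lambda|/\sqrt\lambda$. By the Phragm\'en-Lindel\"of principle, $\widetilde B$ is bounded on $0\le\arg\lambda\le\phi$. Lindel\"of's theorem then forces its limits along the two rays to agree, a contradiction.
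\end{proof}

\section{Appendix: An interpolation lemma}

The next lemma was used in the proof of Lemma \ref{lem:decouple}. It combines periodic analytic families, as in \cite{Cwi}, with the level set decomposition of real interpolation. What matters for us is that the constant stays bounded as the two exponents approach each other.

\begin{lemma}\label{lem:interp}
Let $1<p<\infty$, $0<|\delta|\le\frac12\min\{\frac1p,\frac1{p'}\}$, and $\frac1{p_\pm}=\frac1p\pm\delta$. Let $(Q_k)_{k\in\Z}$ be bounded operators on $L^2$, finitely many of them non-zero. Suppose that $W(\zeta):=\sum_ke^{-k\zeta}Q_k$ satisfies $\|W(\zeta)\|_{p_\pm}\le1$ for $\Re\zeta=\pm1$. Then, with an absolute constant $C$,
$$\Big(\sum_k\|Q_kf\|_p^p\Big)^{1/p}\le C\|f\|_p,\qquad f\in L^2\cap L^p.$$
\end{lemma}

\begin{proof}
It suffices to bound $\sum_k\lb Q_kf,g_k\rb$ for simple functions with $\|f\|_p=1$ and $\sum_k\|g_k\|_{p'}^{p'}=1$. For $n\in\Z$, let $f_n$ be the part of $f$ where $e^n\le|f|^{p\delta}<e^{n+1}$, and let $g_{k,n}$ be the part of $g_k$ where $e^n\le|g_k|^{p'\delta}<e^{n+1}$. Then, up to a factor $e$,
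\begin{equation}\label{eq:levels}
|f_n|\eqsim e^{\mp n}|f_n|^{p/p_\pm},\qquad|g_{k,n}|\eqsim e^{\pm n}|g_{k,n}|^{p'/p_\pm'}.
\end{equation}
We have $\sum_k\lb Q_kf,g_k\rb=\sum_{n,d\in\Z}I_{n,d}$, where, with $\zeta=\pm1+i\vartheta$,
$$I_{n,d}:=\sum_k\lb Q_kf_n,g_{k,n+d-k}\rb=\int_0^{2\pi}\Big\lb W(\zeta)f_n,\ \sum_ke^{k\zeta}g_{k,n+d-k}\Big\rb\frac{d\vartheta}{2\pi}.$$

Fix $n$, $d$, and a point of $X$. For different $k$, the non-zero numbers $|g_{k,n+d-k}|^{p'/p'_\pm}$ lie in different intervals between consecutive powers of $\exp(1/(|\delta|p_\pm'))\ge e$. Their sum is therefore at most an absolute multiple of the largest one. By \eqref{eq:levels},
$$\Big|\sum_ke^{k\zeta}g_{k,n+d-k}\Big|\lesssim e^{\pm(n+d)}\Big(\sum_k|g_{k,n+d-k}|^{p'}\Big)^{1/p_\pm'}.$$
The hypothesis on $W$ and \eqref{eq:levels} now give
$$|I_{n,d}|\lesssim e^{\pm d}\,\|f_n\|_p^{p/p_\pm}\Big(\sum_k\|g_{k,n+d-k}\|_{p'}^{p'}\Big)^{1/p_\pm'}.$$
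By H\"older's inequality, $\sum_n|I_{n,d}|\lesssim e^{\pm d}$ for both signs. Hence $\sum_n|I_{n,d}|\lesssim e^{-|d|}$, and it remains to sum over $d$.
\end{proof}

\end{document}
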